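# Stability of contact points and formation of vacuum in 2D compressible Navier–Stokes flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a viscous barotropic fluid that partly fills a two-dimensional vessel, in the absence of gravity. The free surface carries surface tension, the fluid slips along the wall, and each contact point moves at a speed determined by the dynamic contact angle. For every acute equilibrium angle we prove that small compatible data give rise to a global solution, unique in its class, which converges exponentially to an equilibrium. The effective viscous flux has a logarithmic singularity at the contact points, and we compute its coefficient. It follows that if a contact point starts from rest and moves at all, then vacuum forms there in finite time. This happens for arbitrarily small smooth data with positive density.

## 1. Introduction

### 1.1. Equations in the moving domain

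Let $I=(-1,1)$. The vessel is a connected open set $\mathcal V\subset\mathbb R^2$ with smooth boundary. We assume that $\mathcal V\cap\{y_2>-1\}=I\times(-1,\infty)$ and that $\mathcal V\cap\{y_2\le0\}$ is bounded. The fluid occupies
$$\Omega(t)=(\mathcal V\cap\{y_2\le 0\})\cup\{y_1\in I,\ 0<y_2<\zeta(y_1,t)\}.$$
Its boundary consists of the graph $\Sigma(t)$ of $\zeta$ and the wetted wall $\Gamma(t)$. The outward unit normal is $n$ and the unit tangent is $\tau$.

The density $\rho$ and the velocity $u$ determine the pressure and the viscous stress,
$$P=\bar P\rho^\gamma,\qquad S(u)=\mu(\nabla u+\nabla u^T)+\mu'(\operatorname{div}u)\,\mathrm{Id},$$
where $\gamma\ge1$ and $\bar P,\ \mu,\ \mu+\mu'>0$. Put $\nu=2\mu+\mu'$ and $\mathsf a(s)=s/\sqrt{1+s^2}$. The contact points have speeds $U_\pm=\partial_t\zeta(\pm1,t)$. The contact angles, measured inside the fluid, are given by $\cos\theta_\pm=\pm\mathsf a(\partial_1\zeta(\pm1,t))$. The equations of motion are
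$$
\begin{cases}
\partial_t\rho+\operatorname{div}(\rho u)=0&\text{in }\Omega(t)\\
\rho(\partial_tu+u\cdot\nabla u)+\nabla P=\operatorname{div}S(u)&\text{in }\Omega(t)\\
S(u)n-Pn=(\sigma\,\partial_1\mathsf a(\partial_1\zeta)-p_{ext})n&\text{on }\Sigma(t)\\
\partial_t\zeta=u_2-u_1\partial_1\zeta&\text{on }\Sigma(t)\\
u\cdot n=0,\quad (S(u)n+\beta u)\cdot\tau=0&\text{on }\Gamma(t)\\
\kappa U_\pm=\sigma(\cos\theta_e-\cos\theta_\pm).
\end{cases}\tag{1.1}
$$
Here $\sigma>0$ is the surface tension, $\beta,\kappa>0$ are friction coefficients, $p_{ext}$ is the exterior pressure, and $\theta_e$ is Young's angle. We assume throughout that $0<\theta_e<\pi/2$.

### 1.2. Equilibrium

At rest the free surface is a circular arc $\zeta_e$ with $\mathsf a(\zeta_e')=y_1\cos\theta_e$, and the pressure equals $p_{ext}-\sigma\cos\theta_e$. We assume that this number is positive. We choose the unit of mass so that the equilibrium density is $1$, which means that $\bar P=p_{ext}-\sigma\cos\theta_e$.

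Vertical translates of the arc are equilibria of different mass. We fix one with $\min\zeta_e>0$ and write $\Omega,\Sigma,\Gamma$ for its domain, surface and wetted wall. The corners of $\Omega$ are $x_\pm=(\pm1,\zeta_e(\pm1))$.

### 1.3. Background on the model

A contact line that moves without slip dissipates energy at an infinite rate [16]. The combination in (1.1) of Navier slip with a law for the contact speed was proposed by Ren and E [21].

For incompressible fluids this model now has a substantial theory. Guo and Tice proved stability estimates for 2D Stokes flow [9] and 2D Navier–Stokes flow [10], and the corresponding solutions were constructed in [26] and [11]. Drops are treated in [23, 24]. Guo, Tice and Yang [12] recently obtained a priori estimates in three dimensions.

These incompressible flows are not smooth. Fricke, Köhne and Bothe [7] showed that a $C^1$ velocity forces the relation $2\mu\dot\theta=\beta U$, which is incompatible with relaxation of the angle. For Stokes flow with a small fixed angle, Gnann, Knüpfer, Lam, Masmoudi and Sauer [8] constructed local solutions and proved that the pressure diverges logarithmically at a moving contact point.

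An incompressible pressure is a Lagrange multiplier, so such a singularity can be absorbed in a weighted norm. In a compressible fluid it acts on the density, which is both a coefficient of the momentum equation and the solution of a transport equation. The classical theory of compressible viscous free surfaces, such as [22], concerns surfaces that do not meet a wall, and it keeps the density between two positive constants. Corner singularities in fixed polygons are surveyed in [18]. For inviscid compressible waves with acute contact angles, local well-posedness was recently proved by Huang, Li and Wang [15].

We know of no earlier existence theorem for (1.1), even locally in time. We construct global solutions and show that their density generally degenerates. By contrast, one-dimensional flows with constant viscosity cannot form vacuum [14].

### 1.4. Reformulation in the equilibrium domain

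Write $\zeta=\zeta_e+\eta$, and let $\bar\eta=\mathsf E\eta$ be the extension to $\Omega$ constructed in Appendix A. For small $\eta$, the map $\Phi(x,t)=x+\bar\eta e_2$ takes $\Omega$ onto $\Omega(t)$. We pull all fields back by $\Phi$ without renaming them. We set $J=\det D\Phi$ and $\nabla_{\mathcal A}=(D\Phi)^{-T}\nabla$, and the subscript $\mathcal A$ marks every pulled-back operator.

For a vector field $\phi$ let $\phi_N=(\phi_2-\zeta_e'\phi_1)|_\Sigma$, viewed as a function on $I$. Define $v$ by
$$u=Mv,\qquad M=\mathrm{Id}+(\partial_1\bar\eta+\zeta_e'\partial_2\bar\eta)\,e_2\otimes e_1 .$$
The kinematic conditions then become linear: $v\cdot n=0$ on $\Gamma$ and $\partial_t\eta=v_N$.

The material derivative is $D_t=\partial_t+w\cdot\nabla$, where
$$W=u-\partial_t\Phi,\qquad w=(D\Phi)^{-1}W .$$
The field $w$ is tangent to $\Sigma$ and to $\Gamma$, and $w_1=u_1=v_1$. Finally, set
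$$\ell=\log\rho,\qquad p=P-\bar P,\qquad F=\nu\operatorname{div}_{\mathcal A}u-p .$$
The function $F$ is the effective viscous flux. In terms of it, conservation of mass reads
$$\nu D_t\ell+p=-F.\tag{1.2}$$

## 2. Main results and discussion

### 2.1. Main results

Our norms are built from dyadic pieces of $\Omega$. Fix a small $r_*>0$ and let
$$A_0=\{x\in\Omega:\ |x-x_+|,\,|x-x_-|>r_*/e\},$$
$$A_{\pm j}=\{x\in\Omega:\ e^{-j-1}<|x-x_\pm|/r_*<e^{-j+1}\},\qquad j\ge1.$$
Let $r:\bar\Omega\setminus\{x_\pm\}\to(0,1)$ be smooth and equal to $|x-x_\pm|$ on $A_{\pm j}$ for $j\geq1$. Put $r_j=e^{-|j|}$, $\hat\nabla=r\nabla$ and $\langle s\rangle=1+|s|$.

We write $|f|_{k,j}$ for the $H^k$ norm of $f$ on $A_j$, computed after dilating $A_j$ by $1/r_j$, and $H^k_j$ for the resulting space. The norm $|f|_{k+1/2,j}$ is defined in the same way on the interval $I_j$ below $\Sigma\cap\bar A_j$. For $k\le2$ set
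$$\|f\|_{K^k}^2=\sum_{j\in\mathbb Z}r_j^2|f|_{k,j}^2,\qquad \|L+\xi\|_{Z^k}^2=|L|^2+\sum_{j\in\mathbb Z}|\xi|_{k+1/2,j}^2,$$
where $L$ is an affine function on $I$. Thus $K^0=L^2(\Omega)$ and $Z^1\subset C(\bar I)$.

A subscript $\lambda$ on a space of functions of time indicates the measure $e^{2\lambda t}dt$. We define
$$[f]_{k,j}^2=\sum_{i\le k}\|\partial_t^if\|^2_{L^2_\lambda H_j^{k-i}},\qquad\|f\|_{\mathbb K^k}^2=\sum_jr_j^2[f]_{k,j}^2,\qquad\|f\|_{\mathbb Z^k}^2=\sum_{i\le k}\|\partial_t^if\|^2_{L^2_\lambda Z^{k-i}}.$$
With $\mathsf Dv=(\nabla v,\ v_1/r,\ r^{-3/4}v)$ and $\alpha=1/32$, let
$$\|(v,\eta)\|_{\mathbb X}=\|\mathsf Dv\|_{\mathbb K^2}+\|\partial_1\eta\|_{\mathbb Z^2}+\sum_\pm\|U_\pm\|_{H^2_\lambda},$$
$$\|f\|_{\mathbb P}=\sup_j\big(r_j^\alpha\|f\|_{L^2_\lambda H^2_j}+r_j^{3/4}[f]_{2,j}\big).$$
The size of a solution is measured by
$$\mathcal E=\|(v,\eta)\|_{\mathbb X}+\|(\rho-1,p)\|_{\mathbb P}+\sup_{t,j}\big(|\hat\nabla\ell|_{1,j}+\langle j\rangle^{-1}\|\ell\|_{L^\infty(A_j)}\big).$$

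Smooth data $(\rho^0,u^0,\zeta^0)$ determine the time derivatives of $(\rho,u,\zeta)$ at $t=0$ through the three evolution equations in (1.1). We call the data *compatible* if the remaining conditions in (1.1), and their first two time derivatives, hold at $t=0$. We write $\mathcal E_0$ for the $C^{12}$ norm of $(\rho^0-1,u^0,\zeta^0-\zeta_e)$.

**Theorem 2.1.** *Let $0<\theta_e<\pi/2$. There are constants $\lambda,\delta_0,C>0$ with the following property. For compatible data with $\mathcal E_0\le\delta_0$, problem (1.1) has a solution on $[0,\infty)$ such that $\mathcal E\le C\mathcal E_0$ and*
$$P+|\nabla u|\le b_*(t)\langle\log r\rangle\quad\text{for some }b_*\in L^2_{loc}([0,\infty)).\tag{2.1}$$
*It is the only solution with these data that satisfies $\mathcal E\le C\delta_0$ and (2.1). If $2\eta_\infty=\int_{\Omega(0)}\rho^0-|\Omega|$, then*
$$\|u(t)\|_{H^1}+\|\rho(t)-1\|_{L^2}+\|\eta(t)-\eta_\infty\|_{C^1(\bar I)}\le C\mathcal E_0e^{-\lambda t}.\tag{2.2}$$

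These solutions have $\theta_\pm\in H^2_{loc}$, so the functions
$$a_\pm(t)=\frac{\beta U_\pm(t)-2\mu\dot\theta_\pm(t)}{\theta_\pm(t)}$$
are continuous. They govern the behavior of the flow at the contact points.

**Theorem 2.2.** *Consider the solution of Theorem 2.1 near one of the contact points, and drop the subscript $\pm$.*

1. *For almost every $t>0$ we have $F=(a(t)+o(1))\log(1/r)$ as $r\to0$.*
2. *For every $t>0$ with $a(t)>0$ there are $s,C_t>0$ such that $\rho(\cdot,t)\le C_tr^s$ near the contact point.*
3. *Suppose that $U(t)>0$ for some $t$, or that $U(0)=0$ and $U\not\equiv0$. Then $a>0$ on a nonempty open set of times, so vacuum forms at the contact point.*
4. *If $U\not\equiv0$, then on some bounded time interval $\log\rho$ is unbounded near the contact point.*

**Corollary 2.3.** *Let $\varphi\in C_c^\infty(\Omega)$ have nonzero integral. For every sufficiently small $\delta\ne0$, the global solution with data $(1+\delta\varphi,0,\zeta_e)$ forms vacuum in finite time at each contact point.*

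*Proof.* All initial time derivatives of the perturbation vanish near $\partial\Omega$. Hence the data are compatible and $U_\pm(0)=0$. Since $\eta_\infty\neq0$, both contact points move, and Theorem 2.2(3) applies. ∎

We do not treat gravity or angles $\theta_e\ge\pi/2$. The restriction on the angle is used in Lemma 5.1(b), where it keeps the trace-free strain bounded.

### 2.2. Summary of the method

The logarithm in $F$ causes three difficulties. The density is not close to $1$ in $L^\infty$, the pressure can be unbounded, and the velocity is not Lipschitz.

**Estimates for a given density.** We use two time derivatives of the energy identity and recover $H^{3/2}$ control of the surface from the dissipation. This technique is due to Guo and Tice [9]. We prove a version that allows a degenerate density and controls the slope in $Z^0$, including its endpoint values. The nonlinear capillary force is then an ordinary perturbation.

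**Structure at the corner.** The effective flux and the vorticity satisfy a Cauchy–Riemann system, as in the work of Hoff [13] and Lions [20]. The trace-free strain satisfies another. Weighted estimates of Kondrat'ev type [17] show that the logarithmic part of $\nabla u$ is a pure dilation. Dilations about the corner are isometries of $|dx|^2/r^2$, so we study transport in this metric.

**Estimates for the density.** The remaining distortion of the flow is driven by $\hat\nabla P=\gamma P\hat\nabla\ell$. The factor $P$ can be large, but it is also the rate at which $\hat\nabla\ell$ is damped. Hence $\hat\nabla P$ has a small time integral on each dyadic piece carried by the flow. We integrate in time before taking the supremum over pieces, as is done for frequency blocks in [4].

**Construction.** We delay the coupling by a short time, a device familiar from [3], and cut it off near the corners. Uniqueness follows from an argument of Yudovich type [25]; see [5] for logarithmic estimates of this kind in compressible flow.

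### 2.3. Plan of the paper

Section 3 gives the weak formulation and the approximate system. Section 4 solves the momentum equation for a given density. Sections 5 and 6 contain the corner estimates and the transport estimates. The theorems are proved in Section 7. The appendices deal with function spaces and initial data.

### 2.4. Notation

We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on the vessel, the equilibrium and the physical parameters. "Small" means below a threshold of the same kind. The rate $\lambda>0$ is always small, and constants do not depend on it until it is fixed in Theorem 7.1.

In Sections 3–6 and 7.1, time runs over $(-\infty,T)$ with $T<\infty$, and all perturbations vanish for $t\le-1$. Constants do not depend on $T$. The index $j^*$ refers to the union of $A_j$ and a fixed number of its neighbors. The $L^2(\Omega)$ inner product is $(\cdot,\cdot)$.

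## 3. Weak formulation

### 3.1. Spaces and multipliers

Let
$$V=\{\phi\in H^1(\Omega;\mathbb R^2):\phi\cdot n=0\text{ on }\Gamma\},\qquad V_1=\{\phi\in V:\phi_N\in H^1(I)\}.$$
By Korn's inequality, the form
$$(\!(v,\phi)\!)=\int_\Omega S(v):\nabla\phi+\beta\int_\Gamma v\cdot\phi$$
is coercive on $V$. Since $\phi_1$ vanishes on the vertical walls, the Poincaré inequality on each $A_j$ and the Sobolev inequality give $\|\mathsf D\phi\|_{L^2}\lesssim\|\phi\|_{H^1}$ on $V$.

Let $\{f\}$ be the supremum, over $j$ and $t\le T$, of the $H^2$ norm of $f$ on $(t-1,t)\times A_j$, with $A_j$ dilated as before. Sobolev multiplication in three variables shows that this is an algebra norm which controls $L^\infty$, and that
$$[fg]_{k,j}\lesssim\{f\}[g]_{k,j}\ \ (k\le2),\qquad|f(t)g|_{k,j}\lesssim\{f\}|g|_{k,j}\ \ (k\le1).\tag{3.1}$$
For perturbations we also have $\{f\}\lesssim\sup_j[f]_{2,j}$. In particular $\{r^{3/4}f\}+\|f\|_{\mathbb K^2}\lesssim\|f\|_{\mathbb P}$.

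### 3.2. Formulation

Appendix B replaces the initial data by forces $f^\rho,f^0,f^1,f^\pm$ that act on a fluid initially at rest. They are supported in $-1\le t\le0$ and satisfy
$$|\partial_t^i(f^\rho,f^0,f^1)|_{2,j}+|\partial_t^if^\pm|\lesssim\mathcal E_0\qquad(i\le2,\ j\in\mathbb Z).\tag{3.2}$$
Set
$$\varsigma=\sigma\mathsf a'(\zeta_e'),\qquad R=\sigma\mathsf a(\partial_1\zeta)-\sigma\mathsf a(\zeta_e')-\varsigma\partial_1\eta,\qquad\mathbf n=JM^T(\partial_tM\,v+w\cdot\nabla u).$$
Testing the momentum equation with $M\phi$ and adding the forces gives, for $\phi\in V_1$,
$$
\begin{aligned}
&(m\partial_tv+\rho\mathbf n,\phi)+\int_\Omega J(S_{\mathcal A}(u)-p\,\mathrm{Id}):\nabla_{\mathcal A}(M\phi)+\beta\int_\Gamma Jv\cdot\phi\\
&\quad+\int_I(\varsigma\partial_1\eta+R)\,\partial_1\phi_N+\sum_\pm(\kappa U_\pm-f^\pm)\phi_N(\pm1)=(f^0,\phi)+(f^1,\nabla\phi).
\end{aligned}\tag{3.3}
$$
The conditions $v(t)\in V$ and $\partial_t\eta=v_N$ are always understood. The system is closed by
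$$\nu D_t\ell+p=-F+\nu f^\rho,\qquad m=\rho JM^TM.\tag{3.4}$$
When $\mathcal E$ is small and the forces vanish, (3.3)–(3.4) are equivalent to (1.1). This follows by integration by parts, using (A.1) and the density in $V$ of fields that vanish near the corners.

We now separate the linear part. Define
$$\mathcal L(v,\eta;\phi)=(\!(v,\phi)\!)+\int_I\varsigma\,\partial_1\eta\,\partial_1\phi_N+\kappa\sum_\pm U_\pm\phi_N(\pm1).$$
Then (3.3) takes the form
$$(m\partial_tv,\phi)+\mathcal L(v,\eta;\phi)=(\mathbf G,\mathsf D\phi)-\int_IR\,\partial_1\phi_N+\sum_\pm f^\pm\phi_N(\pm1),\tag{3.5}$$
where
$$\mathbf G\cdot\mathsf D\phi=p\operatorname{div}\phi+(\mathsf B_1\mathsf Dv+p\,\mathsf B_2)\cdot\mathsf D\phi+(f^0-\rho\mathbf n)\cdot\phi+f^1:\nabla\phi .\tag{3.6}$$
The coefficients $\mathsf B_i(x,\Lambda)$ are analytic in $\Lambda=(\nabla\bar\eta,r\nabla^2\bar\eta)$, vanish at $\Lambda=0$, and have bounded $\hat\nabla$-derivatives in $x$.

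Two observations justify (3.6). First, derivatives of $M$ multiply only $v_1$ and $\phi_1$, so they can be grouped as $(r\nabla^2\bar\eta)(v_1/r)$ and $(r\nabla^2\bar\eta)(\phi_1/r)$. Second, there is a smooth field $\mathbf y$ with normal component $1$ on $\Gamma$ and $0$ on $\Sigma$. Hence the friction remainder is a bulk integral:
$$\int_\Gamma(J-1)v\cdot\phi=\int_\Omega\operatorname{div}\big(\mathbf y\,(J-1)v\cdot\phi\big).\tag{3.7}$$

Throughout the proof we write
$$N=\|(v,\eta)\|_{\mathbb X}+\|(\rho-1,p)\|_{\mathbb P}+\mathcal E_0,\qquad\varepsilon=\lambda^{-1/2}N .$$
From (A.3) and $\partial_t\eta=v_N$ we get
$$\{\Lambda\}+\sup_{t,j}|\nabla\bar\eta|_{2,j}\lesssim\lambda^{-1/2}\|(v,\eta)\|_{\mathbb X}\le\varepsilon.\tag{3.8}$$
Each entry of $\mathbf k=(\nabla u,\nabla\partial_t\bar\eta,W/r,\nabla W,w/r,\nabla w)$ is a combination of $\mathsf Dv$ and the two quantities in (A.5), with coefficients analytic in $\Lambda$. For small $\varepsilon$ it follows that
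$$\|\mathbf k(t)\|_{K^1}\lesssim\|\mathsf Dv(t)\|_{K^1},\qquad\|\mathbf k\|_{\mathbb K^2}+\{w\}+\sup_{t,j}|w|_{2,j}\lesssim\|\mathsf Dv\|_{\mathbb K^2}.\tag{3.9}$$

### 3.3. The approximate system

Let $h>0$ be small and put $\mathfrak n=|\log h|$. Let $\chi=\chi_0(|\log r|/\mathfrak n)$, where $\chi_0$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. Define
$$w^h(t)=\chi w(t-h),\qquad F^h(t)=\chi(F-\nu f^\rho)(t-h),\qquad D_t^h=\partial_t+w^h\cdot\nabla .$$
The approximate system consists of (3.3) together with
$$\nu D^h_t\ell+p=-F^h,\qquad m(t)=\rho(t)\,(JM^TM)(t-h).\tag{3.10}$$
All of our constants are independent of $h$.

## 4. Basic estimates

In this section $m$ is any symmetric positive definite matrix field for which $\varepsilon_m=\{r^{3/4}(m-\mathrm{Id})\}$ is small. Both (3.4) and (3.10) give $\varepsilon_m\lesssim\varepsilon$. We assume no uniform lower bound on $m$. Summing over $j$ gives
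$$|m|\lesssim r^{-3/4},\qquad\|\partial_tm(t)\|_{L^2}+\|\partial_t^2m\|_{L^2((t-1,t)\times\Omega)}\lesssim\varepsilon_m.\tag{4.1}$$

### 4.1. The energy and surface estimates

Let $\mathcal D=\|v\|_{L^2_\lambda H^1}+\sum_\pm\|U_\pm\|_{L^2_\lambda}$.

**Lemma 4.1.** *Let $v\in L^2V$ and $\eta\in L^2H^1$ satisfy $\partial_t\eta=v_N$ and $U_\pm\in L^2$. Suppose that*
$$\frac d{dt}(mv,\phi)+\mathcal L(v,\eta;\phi)=\langle\mathcal F,\phi\rangle+\sum_\pm f^\pm\phi_N(\pm1)\quad\text{for all }\phi\in V_1.\tag{4.2}$$
*Then*
$$\mathcal D+\|\partial_1\eta\|_{L^2_\lambda Z^0}\lesssim\mathcal S:=\|\mathcal F\|_{L^2_\lambda V^*}+\sum_\pm\|f^\pm\|_{L^2_\lambda}.$$

By (A.1), the functional $\int_IR\,\partial_1\phi_N$ has the form of the right side of (4.2), with $\mathcal S\lesssim\|R\|_{L^2_\lambda Z^0}$.

*Proof. Step 1 – Energy.* Mollify (4.2) backward in time. The mollified velocity lies in $V_1$, because $\partial_t\eta=v_N$, so we may use it as a test function. By (4.1), $m$ is Lipschitz in time as an operator from $V$ to $V^*$. Friedrichs' lemma therefore disposes of the commutator with $m$. We multiply by $e^{2\lambda t}$, integrate, drop the nonnegative terms at $t=T$ and pass to the limit. This gives
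$$
\begin{aligned}
&\int e^{2\lambda t}\Big((\!(v,v)\!)+\kappa\sum_\pm U_\pm^2\Big)\\
&\quad\le\int e^{2\lambda t}\Big(\lambda(mv,v)+\lambda\int_I\varsigma|\partial_1\eta|^2-\tfrac12(\partial_tm\,v,v)+\langle\mathcal F,v\rangle+\sum_\pm f^\pm U_\pm\Big).
\end{aligned}\tag{4.3}
$$
Consequently $\mathcal D\lesssim\mathcal S+\sqrt\lambda\,\|\partial_1\eta\|_{L^2_\lambda L^2}$.

*Step 2 – Equations for the modes of the slope.* Let $L$ be the affine function with $\pm L(\pm1)=f^\pm-\kappa U_\pm$, and set $\xi=\varsigma\partial_1\eta-L$. For $k\ge1$ let $\xi_k$ and $L_k$ be their coefficients in the basis $\sin(k\pi(x_1+1)/2)$. Put $d=\zeta_e(x_1)-x_2$ and
$$\phi^k=\chi_1(d)\,e^{-kd}\cos\big(k\pi(x_1+1)/2\big)\,e_2,$$
where $\chi_1$ is a cutoff with small support and $\chi_1(0)=1$. Orthogonality in $x_1$ at fixed $d$ gives
$$\Big\|\sum c_k\phi^k\Big\|_{H^1}^2\lesssim\sum kc_k^2,\qquad\Big\|d^{1/8}\sum c_k\phi^k\Big\|_{L^2}^2\lesssim\sum k^{-5/4}c_k^2 .$$
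On the support of these fields $d^{-1/8}r^{-3/4}\in L^{9/4}$, so there $\|d^{-1/8}mv\|_{L^2}\lesssim\|v\|_{H^1}$.

When we test (4.2) with $\phi^k$, the surface and endpoint terms add up to $-k\pi\xi_k/2$. We also have $\partial_t(\xi+L)=\varsigma\partial_1v_N$. From now on let $\xi$ and $L$ include the factor $e^{\lambda t}$. We obtain
$$k\xi_k=g_k^1+\partial_tg_k^2,\qquad\partial_t(\xi_k+L_k)=g_k^3,\tag{4.4}$$
where $g_k^2$ is a constant multiple of $e^{\lambda t}(mv,\phi^k)$. By duality,
$$\int\Big(|L|^2+\sum_k\big(k^{-1}|g_k^1|^2+k^{5/4}|g_k^2|^2+k^{-1}|g_k^3|^2\big)\Big)dt\lesssim\mathcal D^2+\mathcal S^2+\lambda^2\|\partial_1\eta\|^2_{L^2_\lambda L^2}.\tag{4.5}$$
Extend $\xi,L,g^1$ past $T$ by the rule $g(T+t)=-3g(T-t)+4g(T-2t)$. Extend $g^2$ and $g^3$ by the same rule with coefficients $(3,-2)$ and $(3,-8)$, respectively. Then (4.4) and (4.5) hold on $\mathbb R$.

*Step 3 – Frequency analysis.* Take the Fourier transform in time, with dual variable $s$. Let $\mathcal Q(s)$ be the integrand of (4.5) formed with the transforms. The two equations in (4.4) give, respectively,
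$$\sum_{k\ge|s|^{8/9}}k|\hat\xi_k|^2\lesssim\mathcal Q(s),\qquad\sum_{k\le|s|}k|\hat\xi_k+\hat L_k|^2\lesssim\mathcal Q(s).$$
Hence the sum of $k|\hat L_k|^2$ over the overlap $|s|^{8/9}\le k\le|s|$ is $\lesssim\mathcal Q(s)$.

Now $L_k=\frac2{k\pi}\big(L(-1)-(-1)^kL(1)\big)$. For large $|s|$, the sums of $k|\hat L_k|^2$ over the overlap and over all $k\le|s|$ are therefore both comparable to $|\hat L|^2\log|s|$. For bounded $s$ the latter sum is $\lesssim|\hat L|^2$. In either case $\sum_{k\le|s|}k|\hat L_k|^2\lesssim\mathcal Q(s)$, and so $\sum_kk|\hat\xi_k|^2\lesssim\mathcal Q(s)$.

By the description of $Z^0$ in Appendix A, the right side of (4.5) thus controls $\|\partial_1\eta\|^2_{L^2_\lambda Z^0}$. We combine this with Step 1 and absorb the terms containing $\lambda$. ∎

### 4.2. The linear problem

**Proposition 4.2.** *Given $\mathbf G\in\mathbb K^2$, $R\in\mathbb Z^2$ and $f^\pm\in H^2_\lambda$, equation (3.5) has a unique solution in $\mathbb X$. With $\mathcal S_1=\|R\|_{\mathbb Z^2}+\sum_\pm\|f^\pm\|_{H^2_\lambda}$, it satisfies*
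$$\|(v,\eta)\|_{\mathbb X}\lesssim\|\mathbf G\|_{\mathbb K^2}+\mathcal S_1,$$
$$\|\partial_t\mathsf Dv\|_{\mathbb K^1}+\|\partial_t\partial_1\eta\|_{\mathbb Z^1}\lesssim\|\mathbf G\|_{\mathbb K^0}+\|\partial_t\mathbf G\|_{\mathbb K^1}+\mathcal S_1 .$$

*Proof. Step 1 – Time derivatives.* We use Galerkin approximations in $V_1$, with $\eta=\int_{-\infty}^tv_N$. The mass matrices are positive definite and of class $H^2$ in time, so the equations may be differentiated twice. For $i=0,1,2$, the errors $\partial_t^i(m\partial_tv)-\partial_t(m\partial_t^iv)$ are
$$-\partial_tm\,v,\qquad0,\qquad\partial_t^2m\,\partial_tv+\partial_tm\,\partial_t^2v .$$
By (4.1) their norms in $L^2V^*$ are $\lesssim\varepsilon_m\|v\|_{H^2H^1}$, with or without the time weight.

The unweighted energy identities therefore bound the approximations of $(v,\eta,U_\pm)$ in $H^2V\times H^2H^1\times H^2$. A weak limit solves (3.5). Lemma 4.1, applied to its time derivatives of order at most two, gives
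$$\|v\|_{H^2_\lambda H^1}+\sum_\pm\|U_\pm\|_{H^2_\lambda}+\|\partial_1\eta\|_{H^2_\lambda Z^0}\lesssim\|\mathbf G\|_{H^2_\lambda L^2}+\mathcal S_1.$$
The same lemma gives uniqueness. By (3.1), the left side also controls $\|rm\partial_tv\|_{\mathbb K^1}$.

*Step 2 – Spatial derivatives.* At a fixed time, $v$ solves a Lamé system. Its normal component is prescribed, and its tangential component satisfies the natural boundary condition. This problem is coercive, so the usual local estimates [1] apply on each dilated $A_j$. We apply them to $v-\bar ve_2$, where $\bar v$ is the mean of $v_2$ on $A_j$; for bounded $|j|$ we apply them to $v$ itself. For $k=1,2$ we obtain
$$|\nabla v|_{k,j}\lesssim|\mathsf Dv|_{0,j^*}+|\mathbf G|_{k,j^*}+|rm\partial_tv|_{k-1,j^*}+|\partial_t\partial_1\eta|_{k-1/2,j^*}.$$

The normal stress condition expresses $\partial_1(\varsigma\partial_1\eta+R)$ through the traces of $\nabla v$ and $\mathbf G$. If $\varsigma\partial_1\eta+R=L+\xi$ is the decomposition in $Z^0$, it follows that
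$$|\xi|_{k+1/2,j}\lesssim|\xi|_{1/2,j}+r_j\big(|L|+|\nabla v|_{k,j}+|\mathbf G|_{k,j}\big).$$

We sum the squares of the first inequality with weight $r_j^2$, and those of the second without weight. Doing this with $k=1$ for the time-differentiated equation proves the second estimate of the proposition. In particular it controls $\partial_t\partial_1\eta$ in $L^2_\lambda Z^1$. We can then take $k=2$ in the undifferentiated equation, which proves the first estimate. ∎

### 4.3. The momentum equation with a given density

**Proposition 4.3.** *Let $\rho$ and $m$ be given, with $\varepsilon_m$ and $\lambda^{-1/2}(\|(\rho-1,p)\|_{\mathbb P}+\mathcal E_0)$ small. Then (3.3) has a unique solution with $\lambda^{-1/2}\|(v,\eta)\|_{\mathbb X}$ small. It satisfies*
$$\|(v,\eta)\|_{\mathbb X}\lesssim\|p\|_{\mathbb P}+\mathcal E_0,\tag{4.6}$$
$$\|\partial_t\mathsf Dv\|_{\mathbb K^1}+\|\partial_t\partial_1\eta\|_{\mathbb Z^1}\lesssim\|p\|_{\mathbb K^0}+\|\partial_tp\|_{\mathbb K^1}+\varepsilon N+\mathcal E_0.\tag{4.7}$$

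*Proof.* By (3.1) and (3.8), the term $\mathsf B_1\mathsf Dv+p\mathsf B_2$ in (3.6) has $\mathbb K^2$ norm $\lesssim\varepsilon N$. Every term of $\mathbf n$ contains a factor of $w$, since $\partial_tM\,v$ involves only $v_1=w_1$. Hence
$$\|r^{3/4}\rho\mathbf n\|_{\mathbb K^2}\lesssim\{r^{3/4}\rho\}\{w\}\|\mathbf k\|_{\mathbb K^2}\lesssim N^2 .$$
The function $R$ is a power series in $\partial_1\eta$ with smooth coefficients and no terms of degree below two. So (A.2) gives $\|R\|_{\mathbb Z^2}\lesssim N^2$.

The same product estimates show that all of these terms are Lipschitz functions of $(v,\eta)\in\mathbb X$, with constant $O(\varepsilon)$. The result follows from Proposition 4.2 and the contraction principle. ∎

## 5. Elliptic theory near the contact points

### 5.1. Two model problems

We identify $\mathbb R^2$ with $\mathbb C$ and use the complex derivatives $\partial,\bar\partial$. Here $\tau$ is the unit tangent to $\partial\Omega(t)$, and $|\cdot|_{\partial,j}$ is the dilated $H^{3/2}$ norm on $\partial\Omega\cap\bar A_j$.

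Since $\theta_e<\pi/2$, we can fix $c\in(0,1)$ with $2+2c<\pi/\theta_e$. A positive sequence $(\psi_j)_{j\in\mathbb Z}$ is *admissible* if
$$e^{-c}\le\psi_{\pm(j+1)}/\psi_{\pm j}\le e\qquad\text{for }j\ge0 .$$
Sums of admissible sequences are admissible.

**Lemma 5.1.** *Let $\sup_j|\nabla\bar\eta|_{2,j}$ be small, let $\psi$ be admissible, and let $Y\in K^2$ satisfy $\|Y\|_{L^2}\le\psi_0$. Suppose that one of the following holds for all $j$.*

*(a) $Y$ is real and $|r^2\Delta_{\mathcal A}Y|_{0,j}+|Y|_{\partial,j}\le\psi_j$.*

*(b) $Y$ is complex and $|r\bar\partial_{\mathcal A}Y|_{1,j}+|\operatorname{Im}(\tau^2Y)|_{\partial,j}\le\psi_j$.*

*Then $|Y|_{2,j}\lesssim\psi_j$ for all $j$.*

*Proof.* Suppose first that $\bar\eta=0$. Both boundary value problems are elliptic, so local estimates give the claim for bounded $|j|$. They also control the errors made by cutting $Y$ off near one corner.

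Let $\Psi$ be a Möbius map that sends this corner to $0$, and the other intersection of the circle with the wall line to $\infty$. Then $-\log\Psi$ maps a neighborhood of the corner conformally onto a half-strip of width $\theta_e$.

Consider a function on the full strip that grows at most like $e^{|j|}$ along the axis. Suppose that its Laplacian and its Dirichlet data have size $d_k$ in $L^2\times H^{3/2}$ on the $k$th unit piece. The Dirichlet Green function decays at rate $\pi/\theta_e$. Together with local estimates, this bounds the $H^2$ norm of the function on the $j$th piece by
$$C\sum_ke^{-(2+2c)|j-k|}d_k.\tag{5.1}$$
Since $Y\in K^2$ implies $|Y|_{2,j}=O(r_j^{-1})$, this proves (a).

For (b), set $\tilde Y=(\Psi/\Psi')^2Y$. On both sides of the corner $\tau\Psi'/\Psi$ is real, and so
$$\operatorname{Im}\tilde Y=|\Psi/\Psi'|^2\operatorname{Im}(\tau^2Y).$$
Thus $\operatorname{Im}\tilde Y$ solves a Dirichlet problem with $d_k\lesssim r_k^2\psi_k$. As we move into the corner, consecutive ratios of the sequence $r_k^2\psi_k$ lie in $[e^{-2-c},e^{-1}]$. So (5.1) gives $|\operatorname{Im}\tilde Y|_{2,j}\lesssim r_j^2\psi_j$.

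The equation for $\bar\partial\tilde Y$ gives the same bound for $|\hat\nabla\operatorname{Re}\tilde Y|_{1,j}$. Since $\tilde Y=O(r)$, we may integrate outward from the corner and sum a geometric series. This yields $|\tilde Y|_{2,j}\lesssim r_j^2\psi_j$, which proves (b).

For general $\bar\eta$, let $\delta>0$. The number $X=\sup_j|Y|_{2,j}/(\psi_j+\delta r_j^{-1})$ is finite. We move the difference between the perturbed and unperturbed operators into the data and find that
$$X\lesssim1+X\sup_j|\nabla\bar\eta|_{2,j}.$$
Hence $X\lesssim1$, and we let $\delta\to0$. ∎

### 5.2. The effective flux and the strain

The commutator of $\hat\nabla$ with transport is given by
$$\hat\nabla(w\cdot\nabla f)=w\cdot\nabla\hat\nabla f+\Xi\,\hat\nabla f,\qquad\Xi_{ik}=\partial_iw_k-\frac{w\cdot\nabla r}r\,\delta_{ik}.$$
The symmetric part of $\Xi$ is the strain rate of $w$ in the metric $|dx|^2/r^2$. We put
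$$q_j=|\hat\nabla p|_{1,j},\qquad\tilde q_j=\sum_ke^{-c|j-k|}q_k .$$

**Proposition 5.2.** *Let $(v,\eta)$ solve (3.3), with $\varepsilon$ and $\varepsilon_m$ small. There are functions $b,b_1$ of time such that $\mathcal E_0\mathbf 1_{[-1,0]}\le b\le b_1$, $\|b_1\|_{L^2_\lambda}\lesssim N$ and*
$$B:=\|b\|_{L^2_\lambda}+\mathcal E_0\lesssim\|\mathsf Dv\|_{\mathbb K^1}+\|p\|_{\mathbb K^0}+\|\partial_tp\|_{\mathbb K^1}+\varepsilon N+\mathcal E_0.\tag{5.2}$$
*For all $j$ and almost all $t$,*
$$|\hat\nabla F|_{1,j}+\langle j\rangle^{-1}|F|_{2,j}\lesssim b,\tag{5.3}$$
$$|\Xi|_{2,j}\lesssim b_1+\tilde q_j,\qquad|\nabla u|_{2,j}+|w/r|_{2,j}\lesssim\langle j\rangle b_1+|p|_{2,j}+\tilde q_j.\tag{5.4}$$
*Moreover,*
$$\|w/r\|_{L^\infty H^2_j}\lesssim r_j^{-1/4-2\alpha}N,\qquad\|w/r\|_{H^1_\lambda H^2_j}\lesssim r_j^{-1/2-\alpha}N.\tag{5.5}$$

*Proof. Step 1 – The equations.* Define
$$b_0=\|\mathsf Dv\|_{K^1}+\|\partial_t\mathsf Dv\|_{K^1}+\|\partial_t\partial_1\eta\|_{Z^1}+\|p\|_{L^2}+\mathcal E_0\mathbf 1_{[-1,0]},\qquad\Pi=\sup_jr_j^{2\alpha}|p|_{2,j}.$$
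Both have $L^2_\lambda$ norm $\lesssim N$. We abbreviate $\mathsf u_j=|\nabla u|_{2,j}$ and $\mathsf w_j=\sup_t|w|_{2,j}\lesssim N$.

By (3.9) and (A.3), we have $|u|_{2,j}+|\nabla\partial_t\bar\eta|_{2,j}\lesssim b_0$. Also $W_1=0$ on the vertical walls and $W_2=W_1\partial_1\zeta$ on $\Sigma$. The Poincaré inequality then gives
$$|W/r|_{3,j}\lesssim\mathsf u_j+b_0.\tag{5.6}$$

Let $\omega=\operatorname{curl}_{\mathcal A}u$ be the vorticity, and let $z=2\partial_{\mathcal A}\bar u$, which represents the trace-free strain. From (3.3),
$$\nabla_{\mathcal A}F+\mu\nabla_{\mathcal A}^\perp\omega=\mathbf b,\qquad\bar\partial_{\mathcal A}z=\partial_{\mathcal A}\big(\nu^{-1}(F+p)-i\omega\big).\tag{5.7}$$
Here $\nabla^\perp=(-\partial_2,\partial_1)$ and
$$\mathbf b=J^{-1}M^{-T}(m\partial_tv+\rho\mathbf n-f^0+\operatorname{div}f^1).$$
In particular $\mu\Delta_{\mathcal A}\omega=\operatorname{curl}_{\mathcal A}\mathbf b$.

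The stress conditions of (1.1) hold up to traces of $f^1$. Up to sign, the shear stress equals $\mu\operatorname{Im}(\tau^2z)$, so
$$|\operatorname{Im}(\tau^2z)|_{\partial,j}\lesssim b_0 .$$
On the boundary we have the identity $\omega=2(i\tau)\cdot\partial_\tau u+\operatorname{Im}(\tau^2z)$. On $\Gamma$ its first term is a smooth multiple of $u\cdot\tau$. On $\Sigma$, differentiating the kinematic condition gives
$$\omega=\frac{2(\partial_t\partial_1\zeta+u_1\partial_1^2\zeta)}{1+|\partial_1\zeta|^2}+\operatorname{Im}(\tau^2z).\tag{5.8}$$
The normal stress condition gives
$$|\partial_1^2\eta|_{3/2,j}\lesssim\mathsf u_j+|p|_{2,j}+\|\partial_1\eta\|_{Z^1}+\mathcal E_0\mathbf 1_{[-1,0]}.\tag{5.9}$$
Using these formulas, (3.1) and $u_1=w_1$, we arrive at
$$|r\mathbf b|_{1,j}+|\omega|_{\partial,j}\lesssim b_0+(Nr_j^{1/4}+\mathsf w_j)(\mathsf u_j+|p|_{2,j}).\tag{5.10}$$

*Step 2 – An estimate with a small loss.* For $\delta\in(0,1)$ let $\psi_j=r_j^{-2\alpha}+\delta r_j^{-1}$. Since $\nabla u\in K^2$, the number $X=\sup_j\mathsf u_j/\psi_j$ is finite. Lemma 5.1(a), (5.7) and (5.10) give
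$$|\omega|_{2,j}+|\hat\nabla F|_{1,j}\lesssim(b_0+\Pi+NX)\psi_j .$$
The sequence $\psi$ grows geometrically, so integrating $\hat\nabla F$ from $A_0$ gives the same bound for $|F|_{2,j}$. Lemma 5.1(b) gives it for $|z|_{2,j}$.

The quantities $F+p$, $\omega$ and $z$ determine $\nabla_{\mathcal A}u$, so $X\lesssim b_0+\Pi+NX$. We absorb the last term and let $\delta\to0$:
$$\mathsf u_j\lesssim r_j^{-2\alpha}(b_0+\Pi).\tag{5.11}$$

By (5.6), (5.11) and (3.9),
$$\|W/r\|_{L^2_\lambda H^3_j}\lesssim r_j^{-2\alpha}N,\qquad\|W/r\|_{H^2_\lambda H^1_j}\lesssim r_j^{-1}N .$$
The norm in $H^1_\lambda H^2_j$ is bounded by the geometric mean of these two. The norm in $L^\infty H_j^2$ is bounded by the geometric mean of the norms in $L^2_\lambda H^2_j$ and $H^1_\lambda H^2_j$. Multiplying by $(D\Phi)^{-1}$ proves (5.5). In particular $\mathsf w_j\lesssim r_j^{1/2}N$.

*Step 3 – The sharp estimate.* The right side of (5.10) is now $\lesssim b:=b_0+N\Pi$, and (5.2) follows from (4.7). Lemma 5.1(a) with a constant sequence gives $|\omega|_{2,j}\lesssim b$. Then (5.7) gives (5.3).

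The sequence $b+\tilde q_j$ is admissible whenever it is finite. So Lemma 5.1(b) gives $|z|_{2,j}\lesssim b+\tilde q_j$. Together with (5.6), this proves the second bound in (5.4).

*Step 4 – Removing the dilation.* Set
$$b_1=b+\Pi+\|\partial_1\eta\|_{Z^1}+\|\mathbf k\|_{K^2}.$$
The bound on $\Xi$ is immediate for bounded $|j|$. For large $|j|$, let $\bar c$ be the mean of $\frac12\operatorname{div}_{\mathcal A}u$ on $A_j$. Let $D_{\mathcal A}u$ denote the physical Jacobian matrix of $u$. Step 3 gives
$$|D_{\mathcal A}u-\bar c\,\mathrm{Id}|_{2,j}\lesssim b+\tilde q_j .$$
Differentiating $W=D\Phi\,w$, we find that
$$Dw-\bar c\,\mathrm{Id}=(D\Phi)^{-1}\big[(D_{\mathcal A}u-\bar c\,\mathrm{Id})D\Phi-D\partial_t\Phi-D^2\Phi(w,\cdot)\big].$$
By (A.4), (5.9) and (5.11), the last term has $H^2_j$ norm $\lesssim\mathsf w_jr_j^{-2\alpha}b_1\lesssim b_1$.

The field $\tilde w=w-\bar c(x-x_\pm)$ has the same matrix $\Xi$ as $w$. Its normal component is $0$ on $\Gamma$ and $O(|\bar c|r^2)$ on $\Sigma$. The Poincaré inequality and (5.11) therefore give
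$$|\Xi|_{2,j}\lesssim|\nabla\tilde w|_{2,j}+r_j|\bar c|\lesssim b_1+\tilde q_j .\qquad∎$$

## 6. Estimates for the density

**Proposition 6.1.** *Suppose that the approximate system has a solution on $(-\infty,T]$ with $\varepsilon$ small, and let $N$ and $B$ refer to this interval. Then the first equation in (3.10) determines $\ell$ uniquely on $(-\infty,T+h]$. On this longer interval,*
$$\|(\rho-1,p)\|_{\mathbb P}\lesssim\sqrt{BN},\qquad|\hat\nabla\ell|_{1,j}+\langle j\rangle^{-1}\|\ell\|_{L^\infty(A_j)}\lesssim\varepsilon.\tag{6.1}$$
*On $(-\infty,T)$ we have $P+|\nabla u|\lesssim(1+b_2(t))\langle\log r\rangle$, where $\|b_2\|_{L^2}\lesssim N$.*

*Proof. Step 1 – Existence.* The function $\Upsilon=e^{-\gamma\ell}=\bar P/P$ must satisfy the linear equation
$$\frac\nu\gamma D_t^h\Upsilon+\bar P(\Upsilon-1)=F^h\Upsilon.\tag{6.2}$$
Up to time $T+h$ we know $w^h\in L^2H^3(\Omega)$ and $F^h\in L^2H^2(\Omega)$. Both vanish for $r\le h^2$, and $w^h$ is tangent to the boundary. Hence $w^h$ has a $C^1$ flow $\mathcal T_t$, with $\mathcal T_t=\mathrm{id}$ for $t\le-1$, and (6.2) has a unique solution in $C_tH^2$. Along trajectories,
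$$\Upsilon(t)=\frac{\gamma\bar P}\nu\int_{-\infty}^t\exp\Big(\frac\gamma\nu\int_s^t(F^h-\bar P)\Big)\,ds>0.\tag{6.3}$$
This defines $\ell$, and $\ell=0$ for $r\le h^2$.

Let $\Xi^h$ be the commutator matrix of $w^h$, so that
$$\Xi^h(t)=\big(\chi\Xi+\hat\nabla\chi\otimes w/r\big)(t-h).$$
All $\hat\nabla$-derivatives of $\chi$ are $O(1/\mathfrak n)$, and $\chi$ vanishes on $A_k$ unless $\langle k\rangle\lesssim\mathfrak n$. Since $p$ vanishes near the corners, we also have $|p|_{2,k}\lesssim\sum_iq_i$. Thus (5.4) yields
$$|\Xi^h(t)|_{2,k}\lesssim\Big[b_1+\sum_i\big(e^{-c|k-i|}+\mathfrak n^{-1}\big)q_i\Big](t-h).\tag{6.4}$$
In the same way, $F^h$ satisfies (5.3) with $b^h(t)=b(t-h)$ in place of $b$. We note that $\|b_1\|_{L^1}\lesssim\varepsilon$.

*Step 2 – The flow is bi-Lipschitz in the metric $|dx|^2/r^2$.* Let $Q_j(t)=\mathcal T_t(A_j)$ and $G=\hat\nabla\ell$. Define
$$y_j^2=\int_{Q_j(t)}\big(|G|^2+|\hat\nabla G|^2\big)\frac{dx}{r^2},\qquad P_j=\sup_{Q_j(t)}P,\qquad\Xi_j=\max_{A_k\cap Q_j(t)\ne\emptyset}|\Xi^h|_{2,k}.$$
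The functions $y_j$ and $\Xi_j$ vanish identically except for $O(\mathfrak n)$ indices. Fix a small constant $\delta_1$, and consider the maximal time interval on which
$$y_j(t)+\int_{-\infty}^t\Xi_j\le\delta_1\quad\text{for all }j.\tag{6.5}$$

On this interval $\mathcal T_t$ distorts the metric by at most a factor $2$. By (5.5), points of $A_0$ move a distance $O(\varepsilon)$. The same estimate shows that in time $h$ every point moves a distance $\lesssim h\cdot h^{-5/8}N\le1$. We draw three conclusions.

- The Sobolev and Morrey inequalities hold on $Q_j(t)$ with uniform constants.
- Each $Q_j(t)$ meets boundedly many $A_k$, and conversely. When they meet, $\langle j\rangle$ and $\langle k\rangle$ are comparable.
- If $A_k$ meets $Q_j(t)$ and $A_i$ meets $Q_{j'}(t-h)$, then $|j-j'|\lesssim1+|k-i|$.

The oscillation of $\ell$ on $Q_j(t)$ is bounded by the $L^4$ norm of $G$, and hence by $Cy_j$. So $P$ is comparable to $P_j$ throughout $Q_j(t)$.

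Differentiating the density equation gives
$$D_t^hG+\tfrac\gamma\nu PG=-\Xi^hG-\tfrac1\nu\hat\nabla F^h,$$
$$D_t^h\hat\nabla G+\tfrac\gamma\nu P\hat\nabla G=-\Xi^h\hat\nabla G-\hat\nabla(\Xi^hG)-\tfrac{\gamma^2}\nu P\,G\otimes G-\tfrac1\nu\hat\nabla^2F^h .$$
The divergence of $w^h$ with respect to $dx/r^2$ is $\operatorname{tr}\Xi^h$. The $L^2$ estimate on $Q_j(t)$ therefore reads
$$y_j'+2c_1P_jy_j\le C\big(\Xi_jy_j+P_jy_j^2+b^h\big)$$
for some $c_1>0$. For small $\delta_1$ this implies
$$y_j'+c_1P_jy_j\le C\big(\Xi_jy_j+b^h\big),\qquad\text{and hence}\qquad\sup_ty_j+\int P_jy_j\,dt\lesssim\varepsilon.\tag{6.6}$$

Since $\hat\nabla p=\gamma PG$, the number $q_i$ is bounded by $C\sum P_jy_j$, the sum being over those $Q_j(t)$ that meet $A_i$. So (6.4) gives, for some $c_2>0$,
$$\Xi_j(t)\lesssim\Big[b_1+\sum_{|j'|\le C\mathfrak n}\big(e^{-c_2|j-j'|}+\mathfrak n^{-1}\big)P_{j'}y_{j'}\Big](t-h).$$
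Integrating in time and using (6.6), we find that $\int\Xi_j\,dt\lesssim\varepsilon$. For small $\varepsilon$ this improves (6.5). Hence (6.5) and (6.6) hold up to time $T+h$.

The functions $p$ and $\ell$ have the same sign. So on $Q_j(t)$ we have $\nu|\ell|\le\int|F^h|\,dt\lesssim\varepsilon\langle j\rangle$. This proves the second bound in (6.1).

*Step 3 – Decay.* Integrating the density equation along a trajectory in $Q_j$ gives
$$\int_s^tP_j\ge\bar P(t-s)-C\varepsilon\langle j\rangle .$$
Put $\tilde b(t)=\int_{-\infty}^te^{-c_3(t-s)}b^h(s)\,ds$, with $c_3>0$ small. The differential inequality in (6.6) now gives $y_j\lesssim e^{C\varepsilon\langle j\rangle}\tilde b$. Equation (6.2) gives $|\Upsilon-1|\lesssim\langle j\rangle e^{C\varepsilon\langle j\rangle}\tilde b$ on $Q_j(t)$. For small $\varepsilon$ and $\lambda\le c_3/2$ we conclude that
$$|(\ell,\rho-1,p)|_{2,j}\lesssim r_j^{-\alpha}\,\tilde b,\qquad\|\tilde b\|_{L^2_\lambda}+\|\tilde b\|_{L^\infty}\lesssim B.\tag{6.7}$$

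*Step 4 – Time derivatives.* We have
$$\partial_t\ell=-(w^h/r)\cdot G-\nu^{-1}(p+F^h).$$
Thus (5.5) and (6.7) give $\|\partial_t\ell\|_{L^2_\lambda H^1_j}\lesssim r_j^{-1/4-3\alpha}B$. Interpolating between (5.3) and $\|F\|_{\mathbb K^2}\lesssim N$ gives
$$[F^h]_{1,j}\lesssim(\langle j\rangle r_j^{-1}BN)^{1/2}.$$
We insert these bounds, together with (5.5) and (6.7), into
$$\partial_t^2\ell=-\partial_t(w^h/r)\cdot G-(w^h/r)\cdot\partial_tG-\nu^{-1}(\gamma P\partial_t\ell+\partial_tF^h).$$
The result is $[\ell]_{2,j}\lesssim r_j^{-1/2-5\alpha}\sqrt{BN}$.

By the Gagliardo–Nirenberg inequality, passing from $\ell$ to $\rho-1$ or $p$ costs a factor $e^{C\varepsilon\langle j\rangle}\lesssim r_j^{-\alpha}$. Since $1/2+6\alpha<3/4$, this and (6.7) prove the first bound in (6.1).

*Step 5 – The logarithmic bound.* Let $\mathcal M$ be the Hardy–Littlewood maximal operator in time. Along a trajectory in $Q_j$ we have
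$$\int_s^tF^h\ge-C\langle j\rangle(t-s)\,\mathcal Mb^h(t).$$
So (6.3) gives $P\le\bar P+C\langle j\rangle\mathcal Mb^h$. By (6.1), $|p|_{2,j}\lesssim1+\sup_{A_j}P$. The last assertion now follows from (5.4), with $b_2=b_1+\mathcal Mb^h$. ∎

## 7. Proofs of the main results

### 7.1. A priori estimates

**Theorem 7.1.** *There are $\lambda>0$ and $C_0\ge1$ such that every solution of the approximate system on $(-\infty,T]$, with $h$ and $\varepsilon$ small, satisfies $N\le C_0\mathcal E_0$.*

*Proof.* Let $\mathcal R=(\varepsilon+\sqrt h)N+\mathcal E_0$.

*Step 1 – Reduction to the basic dissipation.* By (4.6) and (6.1) we have $N\lesssim\sqrt{BN}$, and so $N\lesssim B$. To use (5.2) we must estimate
$$\partial_tp=-w^h\cdot\nabla p-\tfrac\gamma\nu P(p+F^h).\tag{7.1}$$
For large $|j|$ we use $r_j[\partial_tp]_{1,j}\lesssim r_j^{1/4}N$. On the finitely many remaining pieces we use (7.1) and (3.1). For every $\delta>0$ this gives
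$$\|\partial_tp\|_{\mathbb K^1}\le\delta N+C_\delta\big(\|\mathsf Dv\|_{\mathbb K^1}+\|p\|_{\mathbb K^1}+\mathcal R\big).$$
Thus $N\lesssim\|\mathsf Dv\|_{\mathbb K^1}+\|p\|_{\mathbb K^1}+\mathcal R$.

Next we test (3.5) with fields in $H^1_0(\Omega)$. Their divergences fill the mean-zero subspace of $L^2$ [2]. We also test with one smooth field having $\phi_N=1$, whose divergence has integral $2$. The integrals over $I$ vanish in both cases, and we obtain
$$\|p\|_{\mathbb K^0}\lesssim\|\mathsf Dv\|_{\mathbb K^1}+\mathcal D+\mathcal R .$$
Apply the inequality $\|f\|_{\mathbb K^1}^2\lesssim\|f\|_{\mathbb K^0}\|f\|_{\mathbb K^2}$ first to $p$ and then to $\mathsf Dv$. After absorption,
$$N\lesssim\mathcal D+\mathcal R.\tag{7.2}$$

*Step 2 – The energy estimate.* By (7.1), the function $g=\partial_tp+\gamma\bar P\operatorname{div}v$ equals
$$-w^h\cdot\nabla p-\tfrac\gamma\nu\,p(p+F^h)-\tfrac{\gamma\bar P}\nu(F^h-F)-\gamma\bar P(\operatorname{div}_{\mathcal A}u-\operatorname{div}v).$$
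The first two terms have $[\cdot]_{0,j}$ norm $\lesssim r_j^{-3/4-\alpha}N^2$, by (5.3), (5.5) and the definition of $\mathbb P$. In the third term, the delay contributes $O(hN)$ to the $\mathbb K^0$ norm and the force contributes $O(\mathcal E_0)$. By (5.3), the cutoff contributes $O(\sqrt hN)$. The fourth term is $O(\varepsilon N)$. Hence $\|g\|_{\mathbb K^0}\lesssim\mathcal R$, and
$$\gamma\bar P\int e^{2\lambda t}(p,\operatorname{div}v)\le\lambda\|p\|^2_{L^2_\lambda L^2}+\int e^{2\lambda t}(p,g)\lesssim\lambda N^2+N\mathcal R .$$

By the proof of Proposition 4.3, all other forces in (3.5) have size $O(\mathcal R)$. So (4.3) gives $\mathcal D^2\lesssim\lambda N^2+N\mathcal R$.

The constants so far do not depend on $\lambda$. We now fix $\lambda$ so small that this estimate and (7.2) yield $N\lesssim\mathcal R$. For small $\varepsilon$ and $h$ it follows that $N\lesssim\mathcal E_0$. ∎

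From now on constants may depend on this $\lambda$.

### 7.2. Uniqueness

**Theorem 7.2.** *Consider two solutions of (3.3)–(3.4) on $[t_0,t_1]$ with the same forces. Suppose that both satisfy (2.1), and that $\mathcal E$ and $\sup|\eta|$ are small for both. If they agree at $t_0$, then they agree on $[t_0,t_1]$.*

*Proof.* Let $\delta$ denote differences. For $t_0<T\le\min(t_0+1,t_1)$ put
$$\mathcal D_T^2=\int_{t_0}^T\big(\|\delta v\|_{H^1}^2+\|\partial_1\delta\eta\|_{Z^0}^2\big)dt .$$
Enlarge $b_*$ so that it works for both solutions and dominates $1+\|\nabla\partial_t\bar\eta\|_{L^\infty}$.

We extend the differences by zero for $t<t_0$ and apply Lemma 4.1. For $m$ we take the mass matrix of the first solution, frozen for $t<t_0$. The right side contains two kinds of terms.

The first kind contains $\delta v$ or $\delta\eta$. By (A.3),
$$\sup_j\big(|\delta\Lambda|_{0,j}+|\nabla\delta\bar\eta|_{1,j}\big)\lesssim\|\partial_1\delta\eta\|_{Z^0}+\|\delta\eta\|_{L^2},$$
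and the right side has norm $\lesssim\mathcal D_T$ in $L^2(t_0,T)$. Every $f\in\mathbb K^2$ satisfies
$$\sum_jr_j^2\|f\|^2_{L^\infty_tL^\infty(A_j)}\lesssim\|f\|_{\mathbb K^2}^2 .$$
It follows that $\|\delta\mathbf k\|_{L^2L^2}\lesssim\mathcal D_T$. It also follows that the terms of this kind in $\delta\mathbf G$ are $O(\mathcal E'\mathcal D_T)$ in $L^2L^2$, where $\mathcal E'=\mathcal E+\sup|\eta|$.

By (A.2), the same bound holds for $\delta R$ in $L^2Z^0$. By Hölder's inequality, it holds in $L^2V^*$ for $\partial_tm\,\delta v$ and $\rho\,\delta(JM^TM)\,\partial_tv$; here we use $\rho\lesssim r^{-\alpha}$ and $\partial_tv\in L^\infty H^1$. All of these terms are absorbed.

The second kind contains $\delta\ell$. We have
$$|\delta p|\lesssim b_*\langle\log r\rangle|\delta\ell|,\qquad|\delta\rho|\lesssim r^{-\alpha}|\delta\ell| .$$
The factor $\delta\rho$ multiplies $\partial_tv\in L^\infty H^1$ and $\mathbf n=O(b_*\langle\log r\rangle)$. We conclude that
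$$\mathcal D_T^2\lesssim\int_{t_0}^Tb_*^2\,\|\langle\log r\rangle\delta\ell\|_{L^2}^2\,dt.\tag{7.3}$$

Now let $D_t$ and $J$ belong to the first solution, and let $\ell^{(2)}$ belong to the second. Then
$$D_t\delta\ell=-(\delta w/r)\cdot\hat\nabla\ell^{(2)}-\delta(\operatorname{div}_{\mathcal A}u).$$
Since $|\hat\nabla\ell^{(2)}|_{1,j}\lesssim1$ and $\delta w/r$ is controlled in $L^2K^1$, the right side is $O(\mathcal D_T)$ in $L^2L^2$.

Put $Y^2=\int_\Omega J|\delta\ell|^2$. We use $\partial_tJ+\operatorname{div}(Jw)=J\operatorname{div}_{\mathcal A}u$. There is no flux through the corners, because $w$ is bounded and $|\delta\ell|\lesssim\langle\log r\rangle$. For every $k\ge1$ we obtain
$$Y(T)^2\lesssim k\int_{t_0}^TY^2+\frac1k\Big(\mathcal D_T^2+\int_{t_0}^Tb_*^2\|\langle\log r\rangle\delta\ell\|_{L^2}^2\Big).$$
Splitting $\Omega$ at $\langle\log r\rangle=k$ gives $\|\langle\log r\rangle\delta\ell\|_{L^2}^2\lesssim k^2Y^2+e^{-k}$. By (7.3) and Gronwall's inequality,
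$$Y(T)^2\lesssim\Big(\int_{t_0}^Tb_*^2\Big)\exp\Big(-k+Ck\int_{t_0}^Tb_*^2\Big).$$
If $C\int_{t_0}^Tb_*^2\le1/2$, we let $k\to\infty$ and find that $\delta\ell=0$. Then (7.3) gives $\delta v=0$, and so $\delta\eta=0$. Finitely many such steps cover $[t_0,t_1]$. ∎

### 7.3. Global existence and decay

*Proof of Theorem 2.1.* Fix a small $h$. The equilibrium solves the approximate system up to $T=-1$.

Suppose that we have a solution up to time $T$ with $N\le C_0\mathcal E_0$. Proposition 6.1 extends $\rho$ to time $T+h$, with $\|(\rho-1,p)\|_{\mathbb P}\lesssim\mathcal E_0$. Then (3.10) determines $m$ up to $T+h$, and Proposition 4.3 extends $(v,\eta)$. The extended solution has $N\lesssim\mathcal E_0$. If $\delta_0$ is small, Theorem 7.1 restores the bound $N\le C_0\mathcal E_0$. By induction, the approximate solution is global.

These bounds and those of Proposition 6.1 are uniform in $h$. Along a sequence $h\to0$, the fields $v,\nabla v,\Lambda,\ell$ converge locally uniformly away from the corners. The speeds $U_\pm$ and the functions $b_2$ converge weakly in $L^2$. The terms $\mathbf G$, $R$ and $m\partial_tv$ are bounded in $L^2L^2$, so the local convergence identifies their weak limits. The limit therefore solves (3.3)–(3.4) and satisfies $\mathcal E\lesssim\mathcal E_0$ and (2.1).

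By Theorem 7.2, it agrees on $[-1,0]$ with the motion constructed in Appendix B. Hence it takes the prescribed data at $t=0$ and solves (1.1) for $t>0$. The same theorem gives uniqueness.

The bound on $\mathcal E$ implies
$$\|v\|_{H^1}+\|\partial_1\eta\|_{Z^1}+\|r^{3/4}(\rho-1)\|_{L^\infty}\lesssim\mathcal E_0e^{-\lambda t}.$$
Since $\partial_t\eta=v_N$, the function $\eta$ converges to a constant at the same rate. The bound $|\rho w|\lesssim r^{-3/4}$ shows that no mass passes through the corners. Conservation of mass then identifies the constant as $\eta_\infty$, which proves (2.2). ∎

### 7.4. Formation of vacuum

*Proof of Theorem 2.2.* The argument is local, so by reflection it suffices to treat the right contact point.

*Item 1.* Proposition 5.2 applies to the solution just constructed. Fix a time $t>0$ at which its estimates hold and $b_1(t)<\infty$. The forces vanish at this time.

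By (5.11), $u$ is continuous up to the corner, where it equals $Ue_2$. On the vertical wall the slip condition gives
$$\omega=-\beta u_2/\mu\to-\beta U/\mu .$$
By (5.5), (5.9) and (5.11), we have $u_1\partial_1^2\zeta\to0$ at the corner. Since $\theta=\pi/2-\arctan\partial_1\zeta(1,t)$, formula (5.8) gives $\omega\to-2\dot\theta$ along $\Sigma$.

We also have $|r\mathbf b|_{1,j}\to0$. Indeed, the sequence $|rm\partial_tv|_{1,j}$ is square summable, and $|r\rho\mathbf n|_{1,j}=O(r_j^{1/4-2\alpha})$.

Let $(\varrho,\varphi)$ be polar coordinates about the physical contact point, so that $\varrho$ is comparable to $r$. Near this point the fluid occupies $3\pi/2-\Theta(\varrho)<\varphi<3\pi/2$. The surface is $C^1$ up to the wall, so $\Theta\to\theta$ and $\varrho\Theta'\to0$ as $\varrho\to0$.

By (5.3), $F$ differs by $O(1)$ from its angular mean $\bar F(\varrho)$. The radial component of the first equation in (5.7) is
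$$\varrho\,\partial_\varrho F=\mu\,\partial_\varphi\omega+\varrho\,\mathbf b\cdot e_\varrho .$$
Averaging in $\varphi$ gives
$$\varrho\bar F'=\frac\mu\Theta\big(\omega|_\Gamma-\omega|_\Sigma\big)+o(1)=-a(t)+o(1).$$
Integration proves item 1.

*Item 2.* By (2.1) and the Poincaré inequality for $W$, we have $|w|\lesssim b_*r\langle\log r\rangle$, after enlarging $b_*$ as in Theorem 7.2. Hence trajectories do not reach the corner. Moreover, on bounded time intervals $\langle\log r\rangle$ changes along them by at most a bounded factor.

Suppose that $a(t)>0$. Choose $t_2>0$ so that $t-2t_2>0$ and $a>0$ on $[t-2t_2,t]$. By (5.3), the error $o(1)$ in item 1 is dominated by $C(b+|a|)$. It therefore tends to zero in $L^1(t-2t_2,t)$, uniformly as $r\to0$.

Consider the trajectory that ends at a point $x$ near the corner at time $t$. Along it we have, for some $c_4>0$,
$$\int_{t'}^tF\ge c_4\log\frac1{r(x)}\qquad\text{for all }t'\in[t-2t_2,\,t-t_2].$$
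Formula (6.3), now with $F$ in place of $F^h$, bounds $\rho(x,t)^{-\gamma}$ from below by a positive multiple of $r(x)^{-\gamma c_4/\nu}$. This proves item 2.

*Item 3.* The contact law says that $U=\mathcal U(\theta)$, where $\mathcal U(\theta)=\sigma(\cos\theta_e-\cos\theta)/\kappa$. This function is increasing and vanishes at $\theta_e$. Suppose that $a\le0$ for all $t>0$, that is,
$$2\mu\dot\theta\ge\beta\,\mathcal U(\theta).$$
If $\theta$ ever exceeded $\theta_e$, it would increase from then on, contrary to (2.2). Hence $\theta\le\theta_e$ and $U\le0$ at all times. If in addition $\theta(0)=\theta_e$, comparison with the constant solution gives $\theta\ge\theta_e$, so $U\equiv0$. Each of the two hypotheses of item 3 is thus contradicted. Since $a$ is continuous, item 3 follows.

*Item 4.* If $a\equiv0$, then $2\mu\dot\theta=\beta\,\mathcal U(\theta)$. The only solution of this equation that converges to $\theta_e$ is constant, and then $U\equiv0$.

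So $U\not\equiv0$ implies that $a$ has a strict sign on some compact time interval. As in item 2, the integrals of $F$ over this interval, along trajectories near the corner, are unbounded. By (1.2), $\ell$ cannot be bounded there. ∎

## Appendix A. Surface spaces and the extension operator

The Lions–Magenes space $H^{1/2}_{00}(I)$ is the midpoint of the interpolation scale between $L^2$ and $H^1_0$ [19]. By Hardy's inequality and interpolation, its squared norm is equivalent to $\sum_j|\xi|^2_{1/2,j}$. It is also equivalent to $\sum_kk\xi_k^2$, where the $\xi_k$ are the sine coefficients. Thus $Z^0$ is the direct sum of this space and the affine functions.

Let $R=L+\xi\in Z^0$ and $\varphi\in H^1(I)$. We expand $\varphi$ in cosines and integrate the term with $L$ by parts. This gives
$$\Big|\int_IR\,\varphi'-L(1)\varphi(1)+L(-1)\varphi(-1)\Big|\lesssim\|R\|_{Z^0}\|\varphi\|_{H^{1/2}}.\tag{A.1}$$

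Functions in $C^3(\bar I)$ belong to $Z^2$. Sobolev multiplication on each $I_j$ gives
$$\|fg\|_{Z^k}\lesssim\|f\|_{Z^k}\|g\|_{Z^1}\ \ (k=0,1),\qquad\|fg\|_{Z^2}\lesssim\|f\|_{Z^2}\|g\|_{Z^1}+\|f\|_{Z^1}\|g\|_{Z^2}.\tag{A.2}$$
If $f\in\mathbb Z^2$, then $f\in L^\infty Z^1$ and $\partial_tf\in L^\infty Z^0$. So (A.2) and the Leibniz rule show that $\mathbb Z^2$ is an algebra.

We now construct $\mathsf E$. Choose extension operators $\mathsf E_j$ from $I_j$ to $A_j$ that are bounded from $H^{k-1/2}$ to $H^k$ for $1\le k\le4$, uniformly after dilation. We take $\mathsf E_0\eta$ to be supported in $\{x_2>0\}$. For $j\ne0$ we arrange that $\mathsf E_j$ preserves affine functions of $x_1$. To do so, we subtract the $L^2$ projection of $\eta$ onto these functions before extending, and add it back afterward.

Let $(\varphi_j)$ be a partition of unity subordinate to $(A_j)$, with bounded $\hat\nabla$-derivatives, and set $\mathsf E=\sum_j\varphi_j\mathsf E_j$. For $k\le2$ and $v\in V$ we have
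$$|\nabla\mathsf E\eta|_{k+1,j}\lesssim\|\partial_1\eta\|_{Z^k}+\|\eta\|_{L^2},\tag{A.3}$$
$$|\nabla^2\mathsf E\eta|_{2,j}\lesssim|\partial_1^2\eta|_{3/2,j^*}\quad\text{for large }|j|,\tag{A.4}$$
$$\|\nabla\mathsf Ev_N\|_{K^k}+\|(v-(\mathsf Ev_N)e_2)/r\|_{K^k}\lesssim\|\mathsf Dv\|_{K^k}.\tag{A.5}$$
For bounded $|j|$, the required local bounds are the usual trace and extension estimates. For large $|j|$, we obtain (A.3) by subtracting a constant from $\eta$, and (A.4) by subtracting an affine function. For (A.5) we subtract $\bar ve_2$ from $v$, where $\bar v$ is the mean of $v_2$ on $A_j$. We then use the Poincaré inequality
$$|v-\bar ve_2|_{k+1,j^*}\lesssim r_j|\nabla v|_{k,j^*}.$$

## Appendix B. Initial data

Given compatible data, we construct a motion on $-1\le t\le0$ that leads from the equilibrium to these data.

Compute $\partial_t^i(\rho,u)$ for $i\le2$ and $\partial_t^i\zeta$ for $i\le3$ at $t=0$. After subtraction of the equilibrium, they are $O(\mathcal E_0)$ in $C^8$. Extend the bulk fields across the initial surface by higher-order reflection in the vertical direction. This preserves the condition $u\cdot n=0$ on the wall.

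Form the Taylor polynomials in $t$. Multiply their deviations from equilibrium by a cutoff that equals $1$ near $t=0$ and vanishes for $t\le-1/2$. The kinematic condition on the surface then fails by a function $k(y_1,t)=O(t^3)$. We restore it by adding $k(y_1,t)\chi_2(y_2)e_2$ to the velocity, where $\chi_2$ equals $1$ near the surface and vanishes for $y_2\le0$.

The resulting motion is within $C\mathcal E_0$ of equilibrium in $C^6$. It satisfies both kinematic conditions and takes the given data at $t=0$. By compatibility, its residuals in the other equations of (1.1) vanish at $t=0$, together with their first time derivatives.

Pull the residuals back to $\Omega$. Write the two boundary residuals as bulk integrals, using (3.7) and its analogue on $\Sigma$. This defines $f^\rho,f^0,f^1,f^\pm$ for $t\le0$, and we extend them by zero for $t>0$. By (A.3) and (A.4) they satisfy (3.2). The motion solves (3.3)–(3.4) with these forces on $[-1,0]$, and it satisfies the hypotheses of Theorem 7.2.
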